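# Locally Testable Codes of Constant Distance with Logarithmic Redundancy

Claude

*Autonomous unpublished manuscript*

*Abstract*—For every fixed $d=2^{k+1}$ with $k\ge3$, we construct binary linear codes of arbitrarily large length $n$, minimum distance $d$ and redundancy $\mathcal O_d(\log n)$ that are locally testable with $2n/d$ queries and soundness $\Omega(1/d)$. The redundancy has the order of that of BCH codes, which is optimal. The tester performs, up to absolute constants, like that of Reed-Muller codes, whose redundancy is $\Theta((\log n)^k)$. This settles an open problem stated by Gopalan, Vadhan and Zhou, and gives a derandomized hypercube of polynomial size. The parity checks come from curves of Drinfeld modules, and circular shifts of binary exponents turn them into functions of small degree on these curves.

## I. INTRODUCTION

A linear code is locally testable if one random parity check of small weight reveals how far a received word is from the code. We identify a binary word with its support $X$, and a tester for a code $\mathcal C$ with a probability distribution on $\mathcal C^\perp$. If $\mathrm{Rej}(X)$ is the probability that the selected check fails, the tester has soundness $\delta$ when

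$$\mathrm{Rej}(X)\ge\min\{\delta\cdot\mathrm{dist}(X,\mathcal C),\ \epsilon\}\quad\text{for all }X,\tag{1}$$

where dist is the Hamming distance and $\epsilon>0$ is an absolute constant.

We study the regime in which the minimum distance $d$ is fixed and the length $n$ grows. Detecting $d/2$ random errors requires $\Omega(n/d)$ queries. One therefore asks for checks of weight $\mathcal O(n/d)$ and soundness $\Omega(1/d)$, with as little redundancy as possible.

The Hamming bound forces a redundancy of at least $\lfloor\frac{d-1}2\rfloor\log_2n-\mathcal O_d(1)$, and BCH codes attain it. However, their nonconstant dual words have weight close to $n/2$ [2], so they have no light checks. Reed-Muller codes are locally testable [3], and Bhattacharyya *et al.* [4] proved that their tester has the desired parameters. For $d=2^{k+1}$ their redundancy is $\Theta((\log n)^k)$. Barak *et al.* [5] used this tester to build the *short code*, a substitute of quasi-polynomial size for the noisy hypercube, with applications to Unique Games and Sparsest Cut [5], [7]. They asked for shorter codes with the same uses.

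Gopalan, Vadhan and Zhou [6] showed that locally testable codes are equivalent to such derandomized hypercubes. They singled out two open problems [6, Sec. 1.1]. The first, on asymptotically good locally testable codes, was solved in [8], [9]. The second asks whether redundancy $c_d\log n$ is possible in the constant-distance regime. As far as we know, Reed-Muller codes have remained the best construction there. We answer this second question.

***Theorem 1:*** There is an absolute constant $\epsilon_0>0$ with the following property. Let $k\ge3$ and $d=2^{k+1}$. There is a constant $c_d$ such that, for infinitely many $n$, some binary linear code $\mathcal C$ of length $n$ and minimum distance $d$ has redundancy at most $c_d\log_2n$ and a tester satisfying

$$\mathrm{Rej}(X)\ge\min\Big\{\frac{\mathrm{dist}(X,\mathcal C)}{4d},\ \frac{\epsilon_0}{16}\Big\}.\tag{2}$$

Every check has weight $2n/d$, and every coordinate is queried with probability $2/d$.

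Our starting point is the idea behind the bipolar sensing matrices of Amini and Marvasti [1]. Conjugation in $GF(2^r)$ shifts the binary digits of an exponent around a circle, so a long run of zeros bounds the size of a conjugate exponent. They use this to control the weights of a BCH code. We use it to control products of $k$ linear functions on a curve. The proof has three parts:

1) On curves with many functions of very small degree, circular shifts show that a rarely rejected word is explained by a short list of algebraic functions.

2) Checks that involve automorphisms of the curve force these algebraic functions to be rational on the curve.

3) A system of linear equations controls their poles. It forces them to be coordinates of the code, which are then the error locations.

Several ingredients have earlier sources. Randriambololona [10] controlled Frobenius-twisted products of two functions on a curve. Our Drinfeld modules belong to the family of Bassa, Beelen, Garcia and Stichtenoth [11], and the reciprocals of torsion points are the usual Eisenstein series of weight one [12]. The first part uses Prony's method, and the third uses expander codes [13] and a Hecke operator. Excluding small covers in order to glue local lists is a principle from agreement testing [14], [15].

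Section II describes the checks attached to a function field. Section III constructs the space that indexes the coordinates, and Section IV defines the code. Soundness is proved in Section V, and Section VI concludes. The required function fields are constructed in the appendices.

## II. PARITY CHECKS VIA FUNCTION FIELDS

Fix $k\ge3$, and put $d=2^{k+1}$ and $D=2^{k-2}$. For a prime $r$ let

$$q=2^r,\quad u=\frac q2,\quad\gamma=\frac r{u-1},\quad\Theta=k2^{r-r/k},\quad\omega=6D^2\gamma.$$

Since $\Theta\gamma\to0$ as $r\to\infty$, we can fix $r$ such that

$$r>d^2,\qquad30\,\Theta D^3\gamma<1.\tag{3}$$

As $\Theta>r$, it follows that $D\omega<\frac1{64}$, $3\gamma d^2<\frac1{10}$ and $2\gamma(r+1)<\frac12$. A quantity is called *bounded* if it has an upper bound depending only on $k$ and this choice of $r$.

Let $K=\mathbb F_q(g)$ be a rational function field with separable closure $\bar K$, and let $L\subset\bar K$ be finite over $K$. The places of $L$ above $g=\infty$ are called infinite. We identify them with their valuations $v$, normalized by $v(g)=-1$. An element is *integral* if it has no pole at a finite place. Define

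$$\mathcal L_L(\kappa)=\{f\in L:\ f\text{ is integral and }v(f)\ge-\kappa\text{ for all infinite }v\}.$$

The zero divisor of a nonzero element of $\mathcal L_L(\kappa)$ has degree at most $\kappa[L:K]$ over $\mathbb F_q$. We call this the *degree bound*.

### A. Flats and Circular Shifts

Let $V$ be an $\mathbb F_2$-space of dimension greater than $k+1$. A *flat* is an affine subspace of codimension $k$. A subset of $V$ is *even* if it meets every flat in an even number of points. The even sets form a Reed-Muller code of minimum distance $d$. They are exactly the sets over which every Boolean polynomial of degree at most $k$ sums to zero [2].

By [4, Theorem 1], there is an absolute constant $\epsilon_0$, which we take to be at most $\frac18$, such that a set at distance $j$ from this code meets a random flat in an odd number of points with probability at least

$$\min\{j/d,\ \epsilon_0\}.\tag{4}$$

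A monomial in $y_1,\dots,y_w$ is *short* if it is a product of at most $k$ factors $y_e^{2^i}$ and has total degree at most $\Theta$. The constant $1$ is short.

*Lemma 1:* Let $V\subset\mathbb F_q^w$. A subset of $V$ is even if and only if every short monomial sums to zero over it.

**Proof.** The functions $y_e^{2^i}$, $0\le i<r$, span the $\mathbb F_2$-linear maps $V\to\mathbb F_q$. Thus a set is even if and only if every product of at most $k$ of these functions sums to zero over it.

Mark the indices $i$ of such a product on a circle with $r$ positions. Squaring the product shifts all the marks by one position and squares the sum. Some two consecutive marks are at least $r/k$ apart, so after a suitable shift all the marks lie in $[0,r-r/k]$. The shifted product is short. ∎

For finite sets $Y,Z\subset\bar K^w$, write $Y\sim Z$ if every short monomial has the same sum over $Y$ and over $Z$.

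*Lemma 2:* Let $Y\sim Z$ and $|Y|\le D$. Then every linear form that vanishes on $Z$ vanishes on $Y$. If also $|Z|\le D$, then $Y=Z$.

**Proof.** Choose a linear form $z$ that is injective on $Y\cup Z$. For $a<2D=2^{k-1}$ and any linear form $\lambda$, both $z^a$ and $\lambda z^a$ are linear combinations of short monomials. In the first claim we get $\sum_{y\in Y}\lambda(y)z(y)^a=0$, and in the second $\sum_{y\in Y\triangle Z}z(y)^a=0$, for all these $a$. Both claims follow from the invertibility of Vandermonde matrices. ∎

### B. The Test of a Chart

Let $W$ be a nonzero finite-dimensional $\mathbb F_q$-space. Its elements will be the coordinates of the code. A *chart* consists of a field $L$ in which $g=0$ splits into $N_L=[L:K]$ rational places, together with an injective $\mathbb F_q$-linear map

$$\Phi:W\to\mathcal L_L(3\gamma)^w.$$

For a place $P$ above $g=0$, let $\Phi_P(f)\in\mathbb F_q^w$ be the value of $\Phi(f)$ at $P$, and let $V_P=\Phi_P(W)$. Call $P$ *active* if $V_P\ne0$. In that case $\dim_{\mathbb F_2}V_P\ge r$. By the degree bound, at most $3\gamma N_L$ places are inactive.

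The test of the chart selects a uniform active place $P$ and a uniform flat $U\subset V_P$. It rejects $X\subset W$ if $|X\cap\Phi_P^{-1}(U)|$ is odd.

***Theorem 2:*** Suppose that the chart rejects $X$ with probability $\delta<\epsilon_0/4$. Then there is a set $Y\subset\bar K^w$, stable under $\mathrm{Gal}(\bar K/L)$, such that $Y\sim\Phi(X)$ and $|Y|\le4d\delta\le D$. Moreover:

1) the finite places of $L$ above which some coordinate of some $y\in Y$ has a pole have total degree at most $\omega N_L$;

2) for $y\in Y$, the field $L(y)$ embeds over $K$ into $\mathbb F_q((g))$, and it is spanned over $L$ by $\mathcal L_{L(y)}(1)$.

**Proof.** For a polynomial $p$ put $\mu(p)=\sum_{f\in X}p(\Phi(f))$. If $p$ has coefficients in $\mathbb F_q$ and degree $a$, then $\mu(p)\in\mathcal L_L(3a\gamma)$.

At least three quarters of the active places reject with probability at most $4\delta$. They form a set $I$ with $|I|\ge N_L/2$. For $P\in I$, apply (4) and Lemma 1 to the set of points of $V_P$ that have an odd number of preimages in $X$. We obtain $X_P\subset V_P$ with $|X_P|\le4d\delta$ and

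$$\mu(p)(P)=\sum_{x\in X_P}p(x)\quad\text{for every short }p.\tag{5}$$

Let $\nu=\max_{P\in I}|X_P|$ be attained at $P_0$. If $\nu=0$, the degree bound and (3) give $\mu(p)=0$ for all short $p$, and we take $Y=\emptyset$.

Otherwise choose a linear form $z$ over $\mathbb F_q$ that is injective on $X_{P_0}$. This is possible since $q>D^2$. Put

$$\Delta=\det\big(\mu(z^{i+j})\big)_{0\le i,j<\nu}.$$

By (5), at $P\in I$ this matrix is a Vandermonde matrix times its transpose. Hence $\Delta(P)\ne0$ exactly when $|X_P|=\nu$ and $z$ is injective on $X_P$. Let $I'$ be the set of these places. It contains $P_0$, so $\Delta\ne0$.

For $h\in\{z^\nu,y_1,\dots,y_w\}$, let $R_h$ be the univariate polynomial over $L$ of degree less than $\nu$ that satisfies

$$\mu\big(z^iR_h(z)\big)=\mu(z^ih),\qquad0\le i<\nu.$$

By Cramer's rule, $\Delta$ and the coefficients of $\Delta R_h$ lie in $\mathcal L_L(\omega)$. In particular, $|I'|\ge(\frac12-\omega)N_L$.

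At $P\in I'$, the reduction of $R_h$ is the interpolation polynomial sending $z(x)$ to $h(x)$ for $x\in X_P$. Therefore $M(T)=T^\nu-R_{z^\nu}(T)$ reduces to $\prod_{x\in X_P}(T-z(x))$. By Hensel's lemma, $M$ has $\nu$ distinct roots in the completion $\mathbb F_q((g))$ of $L$ at $P_0$. For each root $\xi\in\bar K$ define

$$y(\xi)=\big(R_{y_1}(\xi),\dots,R_{y_w}(\xi)\big).$$

These points have distinct reductions above $P_0$. Let $Y$ be the set of them. It is Galois stable, and $L(y(\xi))=L(\xi)$.

Let $p$ be a short monomial of degree $a$. The $j$th power sum of the roots of $M$ has degree at most $j$ in the coefficients of $M$. Thus $\sum_{y\in Y}p(y)$ is a polynomial of degree at most $a\nu$ in the coefficients of the $R_h$, and

$$\Delta^{a\nu}\Big(\mu(p)-\sum_{y\in Y}p(y)\Big)\in\mathcal L_L(9\Theta D^3\gamma).$$

By (5), this function vanishes on $I'$. Since $9\Theta D^3\gamma<\frac12-\omega$, it is zero. Hence $Y\sim\Phi(X)$.

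Finite poles occur only above zeros of $\Delta$, which proves 1). The element $\Delta\xi$ satisfies a monic equation whose $i$th coefficient from the top lies in $\mathcal L_L(i\omega)$. So $\Delta\xi\in\mathcal L_{L(\xi)}(\omega)$, and its powers of exponent less than $D$ prove 2). ∎

The points of $Y$ need not belong to $\Phi(W)$. They may be irrational over $L$, and they may have larger poles than the elements of $\Phi(W)$. The rest of the construction removes these two obstacles.

## III. THE COORDINATE SPACE

### A. The Function Fields

Let $A=\mathbb F_2[t]$. Fix an irreducible $\mathfrak p\in A$ of degree $3r$, and put $b=2^{3r}$ and $B=b^{r-1}$. The following theorem is proved in the appendices.

***Theorem 3:*** For every $s\ge1$ there are Galois extensions $F\subset F^\sharp$ of $K$ with

$$\Gamma:=\mathrm{Gal}(F/K)=SL_r(A/t^s),\qquad\Gamma_4:=\mathrm{Gal}(F^\sharp/F)=SL_r(A/\mathfrak p).$$

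With $N=|\Gamma|$, they have the following properties.

1) All finite places of $K$ are unramified in $F^\sharp$, and $g=0$ splits completely. The ramification index $e$ of $F/K$ at infinity is divisible by $u^s$.

2) $\dim\mathcal L_F(\gamma)\ge2^{-r^2}N$, and $\mathcal L_F(2r+1)$ spans $F$ over $K$.

3) There is a cyclic group $\Gamma_3$ of $\mathbb F_q$-automorphisms of $F$ whose order is bounded and has only prime factors greater than $r$. A generator sends $g$ to $\zeta g$, with $\zeta$ primitive in $\mathbb F_q$.

4) For each hyperplane $H$ of $(A/\mathfrak p)^r$ there is a map $T_H=c_H\iota_H$, where $\iota_H:F\to F^\sharp$ is a field embedding over $\mathbb F_q$ and $0\ne c_H\in F^\sharp$. These maps preserve integrality, and $\sigma T_H=T_{\sigma H}$ for $\sigma\in\Gamma_4$.

5) Each infinite place $v$ of $F^\sharp$ determines a hyperplane $H(v)$ and infinite places $v_H$ of $F$ such that, for $f\in F$,

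$$v(T_Hf)+\gamma=\rho_H\,\big(v_H(f)+\gamma\big),\qquad\rho_H=\begin{cases}B,&H=H(v),\\1/b,&H\ne H(v).\end{cases}\tag{6}$$

There is a distribution of $v$ under which $v|_F$ and $v_{H(v)}$ are both uniform on the infinite places of $F$.

Only $s$ will grow, and we assume that $u^s\ge2B$.

Write $E_{ij}(a)$ for the elementary matrices. Let $\Gamma_1=SL_r(\mathbb F_2)$, and let $\Gamma_2$ be its conjugate by $E_{12}(t)$. The group that they generate contains the permutation matrices and $[E_{12}(t),E_{23}(1)]=E_{13}(t)$. Taking further commutators gives all elementary matrices, so this group is $SL_r(A)$. We also regard $\Gamma_1$ and $\Gamma_2$ as subgroups of $\Gamma$, which they generate.

Every prime factor of $2^r-1$ exceeds $r>D^2$. The groups $\Gamma_1,\Gamma_2,\Gamma_4$ have orders divisible by $2^r-1$, and they are simple (note that $b\equiv8\not\equiv1\bmod r$). Together with property 3), this gives

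$$\text{every action of }\Gamma_i\ (1\le i\le4)\text{ on at most }D^2\text{ points is trivial.}\tag{7}$$

### B. Spreading the Poles

For $r\ge3$ the group $SL_r(A)$ has Kazhdan's property (T) [16]. Hence the operator that averages over the disjoint union $S_0=\Gamma_1\sqcup\Gamma_2$ has a spectral gap that is uniform over all finite transitive $SL_r(A)$-sets. This operator is positive semidefinite, being the mean of two orthogonal projections.

We can therefore choose $n_0\ge1$, independent of $s$, such that averaging over the set $S$ of words of length $n_0$ in $S_0$ has norm at most $\frac1{64}$ on the functions of mean zero. By the Gilbert-Varshamov bound, there is a binary linear code $\mathcal C_0\subset\mathbb F_2^S$ of rate at least $\frac34$ and relative distance at least $\frac1{32}$.

*Lemma 3:* Let $(f_\sigma)_{\sigma\in S}$ and $(\sigma f_\sigma)_{\sigma\in S}$ both lie in $\mathcal C_0\otimes F$. Let $O$ be a $\Gamma$-orbit of places of $F$, and let $I_Q\subset F$, $Q\in O$, be additive subgroups with $\sigma I_Q=I_{\sigma Q}$ for all $\sigma\in\Gamma$. Then

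$$\Omega=\{Q\in O:\ f_\sigma\notin I_Q\text{ for some }\sigma\in S\}$$

is either empty or has at least $|O|/64$ elements.

**Proof.** Define $\Omega'$ in the same way from $(\sigma f_\sigma)$. For $Q\in\Omega$, the word $(f_\sigma\bmod I_Q)$ is a nonzero element of $\mathcal C_0\otimes(F/I_Q)$, so it has at least $|S|/32$ nonzero entries. For each of these, $\sigma Q\in\Omega'$. The same argument applies starting from $\Omega'$.

Count the pairs $(Q,\sigma)$ with $Q\in\Omega$ and $\sigma Q\in\Omega'$. The expander mixing inequality gives

$$\frac{\max\{|\Omega|,|\Omega'|\}}{32}\le\frac{|\Omega||\Omega'|}{|O|}+\frac{\sqrt{|\Omega||\Omega'|}}{64}.$$

If $\Omega\neq\emptyset$, we divide by the maximum to get the claim. ∎

Put $\ell=2^{r^2+2}$.

*Lemma 4:* There are integers $n_1,\dots,n_\ell\in[0,\gamma e]$, distinct modulo $B$, and functions $a_{ij}\in\mathcal L_F(n_j/e)$, $1\le i\le r+1$, such that more than $\frac{63}{64}$ of the infinite places of $F$ are *good*. Here $v$ is good if for every $j$ there is an $i$ with $v(a_{ij})=-n_j/e$.

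**Proof.** Call an integer $h$ a jump if $\mathcal L_F(h/e)\ne\mathcal L_F((h-1)/e)$. The infinite places have total degree $N/e$, so a jump raises the dimension by at most $N/e$. Thus $[0,\gamma e]$ contains at least $2^{-r^2}e$ jumps.

A residue class modulo $B$ contains at most $\gamma e/B+1\le e/B$ of these jumps. Hence at least $2^{-r^2}B\ge\ell$ classes contain a jump. Choose the $n_j$ to be jumps in distinct classes.

Choose the $a_{ij}\in\mathcal L_F(n_j/e)$ uniformly and independently. Since $\Gamma$ is transitive on the infinite places, the condition $v(a_{ij})>-n_j/e$ defines a proper subspace for every $v$. A given place therefore fails to be good with probability at most $\ell q^{-r-1}=2^{2-r}<\frac1{64}$. ∎

### C. The Linear System

Consider unknowns $f_{\sigma,j,\pi}\in F$, where $\sigma\in S$, $1\le j\le\ell$, and $\pi$ is a word of length at most $n_0$ in $S_0$. Their number $m$ is bounded. Write $f_{\sigma,j}$ when $\pi$ is empty. We impose, for all values of the free indices,

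$$f_{\sigma,j,\tau\pi}=\tau(f_{\sigma,j,\pi})\qquad(\tau\in S_0,\ |\pi|<n_0),\tag{8}$$

$$(f_{\sigma,j})_{\sigma\in S}\in\mathcal C_0\otimes F,\qquad(f_{\sigma,j,\sigma})_{\sigma\in S}\in\mathcal C_0\otimes F,\tag{9}$$

$$\sum_{j=1}^{\ell}\sum_Ha_{ij}\,T_H(f_{\sigma,j})=0.\tag{10}$$

Equation (8) says that $f_{\sigma,j,\pi}=\pi f_{\sigma,j}$. It is written one letter at a time so that each equation involves at most one of the groups $\Gamma_i$.

Let $W\subset F^m$ be the $\mathbb F_q$-space of solutions with integral entries.

***Theorem 4:***

1) A solution of (8)–(10) whose finite poles lie in a set of places of total degree less than $N/64$ belongs to $W$.

2) If $f\in W$, the entries of $f$ lie in $\mathcal L_F(3\gamma)$, and those of each $T_Hf$ lie in $\mathcal L_{F^\sharp}(3\gamma)$.

3) $\dim W\ge N$.

**Proof.** An orbit of finite places has total degree at least $N$, because these places are unramified over $K$. Lemma 3, with $I_Q$ the valuation ring of $Q$, shows that the $f_{\sigma,j}$ in 1) have no finite poles. By (8), neither do the other entries.

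For 2), let $f\ne0$. Call $-v(h)-\gamma$ the *excess* of a function $h$ at an infinite place $v$, and let $M$ be the largest excess of an entry of $f$. By (6), it suffices to prove $BM\le2\gamma$. We may assume $M>0$.

By (8), the excess $M$ is attained by some $f_{\sigma,j}$. Apply Lemma 3 with $I_v=\{h:v(h)>-\gamma-M\}$. It shows that at least $\frac1{64}$ of the infinite places have some $f_{\sigma,j}$ of excess $M$. By Lemma 4 and Theorem 3, there is a place $v$ of $F^\sharp$ such that $v|_F$ is good and $v'=v_{H(v)}$ is one of these places. Fix a $\sigma$ for which $M$ is attained at $v'$.

In (10), the term with indices $j$ and $H(v)$ has excess at most

$$\frac{n_j}e+B\big(-v'(f_{\sigma,j})-\gamma\big)\tag{11}$$

at $v$, with equality if $v(a_{ij})=-n_j/e$. The values of $v'$ lie in $\frac1e\mathbb Z$ and the $n_j$ are distinct modulo $B$. So the numbers (11), for $f_{\sigma,j}\ne0$, are distinct. The largest is at least $BM$, and it is attained for some $i$ because $v|_F$ is good.

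In the $i$th equation, this term can only be cancelled by terms with $H\ne H(v)$. These have excess at most $\gamma+M/b$. Hence $BM\le\gamma+M/b$, which gives $BM\le2\gamma$.

For 3), let $h=\dim\mathcal L_F(\gamma)$. Take all $f_{\sigma,j}$ in $\mathcal L_F(\gamma)$ and define the other entries by (8). The conditions (9) leave a space of dimension at least $\ell|S|h/2\ge2|S|N$.

The operator $\sum_HT_H$ has $\Gamma_4$-invariant values, and by (6) it preserves $\mathcal L_F(\gamma)$. So each of the $(r+1)|S|$ equations (10) takes values in $\mathcal L_F(2\gamma)$, whose dimension is at most $2\gamma N+1\le N/(r+1)$. At least $|S|N$ dimensions remain. ∎

## IV. CODE CONSTRUCTION

The code is obtained as follows.

1) Given $k$, choose $r$ as in (3). Choose $s$ with $u^s\ge2B$, and form the space $W$. The length is $n=|W|$.

2) Define three charts over $F$ and one over $F^\sharp$ by

$$\Phi_i(f)=(\sigma f)_{\sigma\in\Gamma_i}\quad(i=1,2,3),\qquad\Phi_4(f)=(T_Hf)_H.\tag{12}$$

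These are charts by Theorem 4, since $\Gamma_1,\Gamma_2,\Gamma_3$ preserve $\mathcal L_F(3\gamma)$.

3) The tester selects one of the four charts uniformly and applies its test.

4) Let $\mathcal C$ be the set of all $X\subset W$ that are never rejected.

Each check is supported on an affine subspace of $W$ of codimension $k$ over $\mathbb F_2$. Its weight is $n/2^k=2n/d$, and a given coordinate is queried with probability $2/d$.

The checks at one place of one chart span a space of dimension at most $|V_P|$, which is bounded. The four charts have $(3+|\Gamma_4|)N$ places in total, while $\log_2n\ge N$ by Theorem 4. The redundancy is therefore at most $c_d\log_2n$, and $n\to\infty$ with $s$.

An $\mathbb F_2$-subspace of $W$ of dimension $k+1$ satisfies all the checks, so $\mathcal C$ has a word of weight $d$. Now let $0<|X|<d$. Since $3\gamma d^2<1$, the degree bound gives an active place $P$ of the first chart at which the elements of $X$ have distinct values. Their image is a nonempty set of fewer than $d$ points, so it is not even. Thus $X\notin\mathcal C$, and the minimum distance is $d$.

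## V. RECONSTRUCTION OF THE ERRORS

It remains to prove (2). We first exclude irrational points, using the following known fact.

For $r\ge5$, every central extension of $SL_r(\mathbb F_2[t]/t^s)$ splits. Indeed, this holds for the Steinberg group $St_r$ of any ring [17, Sec. 5]. For our ring $St_r=SL_r$, because $K_2(\mathbb F_2[t]/t^s)=0$ [18] and $K_2$ of a local ring is stable from rank three on [19].

*Lemma 5:* Let $F'/F$ be separable of degree at most $D$. Suppose that the actions of $\Gamma_1$, $\Gamma_2$ and $\Gamma_3$ on $F$ extend to actions on $F'$. Suppose also that $F'$ embeds over $K$ into $\mathbb F_q((g))$ and is spanned over $F$ by $\mathcal L_{F'}(1)$. Then $F'=F$.

**Proof.** Let $J=\mathrm{Aut}(F'/F)$, so that $|J|\le D$. Let $\tilde\Gamma$ be the group generated by the extended actions of $\Gamma_1$ and $\Gamma_2$. By (7), it centralizes $J$. Hence $\tilde\Gamma\to\Gamma$ is a central extension, and it splits. As $\tilde\Gamma$ is generated by perfect groups, this map is an isomorphism.

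Consequently $\mathrm{Aut}(F'/K)=\tilde\Gamma\times J$. This group is normalized by $\Gamma_3$. By (7), there is no nontrivial homomorphism $\tilde\Gamma\to J$, so $\Gamma_3$ normalizes $\tilde\Gamma$. It therefore acts on the fixed field $E$ of $\tilde\Gamma$. Since $[E:K]=[F':F]$, it suffices to show that $E=K$.

Put $\kappa=2r+2$. By Theorem 3, $\mathcal L_{F'}(\kappa)$ spans $F'$ over $K$. Taking traces, we see that $\mathcal L_E(\kappa)$ spans $E$ over $K$.

The group $\Gamma_3$ permutes the places of $E$ above $g=0$. There are at most $D$ of them, so it fixes each one. Under the embedding $E\subset\mathbb F_q((g))$, its generator thus acts as the substitution $g\mapsto\zeta g$. Hence $\mathcal L_E(\kappa)$ has a basis of eigenvectors, and the exponents in the expansion of each eigenvector are congruent modulo $q-1$.

Let $h=cg^i+\cdots$ be such an eigenvector, with $c\ne0$. The degree bound gives $0\le i\le D\kappa$. Then $h-cg^i$ belongs to $\mathcal L_E(D\kappa)$ and vanishes to order at least $q-1>D^2\kappa$. So $h=cg^i\in K$, and $E=K$. ∎

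**Proof of Theorem 1.** Suppose that $\mathrm{Rej}(X)<\epsilon_0/16$. Each chart then rejects $X$ with probability $\delta_i<\epsilon_0/4$. Theorem 2 gives sets $Y_i\sim\Phi_i(X)$ with $|Y_i|\le4d\delta_i\le D$.

*Step 1: one component separates the points.* Fix $i$, and let $L$ be the field of the chart. A point of $Y_i$ has components $y_j\in\bar K^m$, where $j$ ranges over $\Gamma_i$ if $i\le3$ and over the hyperplanes if $i=4$. In both cases $\Gamma_i$ is transitive on the indices.

Let $\hat\Gamma_i$ be the group of automorphisms of $\bar K$ whose restriction to $L$ lies in $\Gamma_i$. It acts on points by $(\sigma y)_{\sigma j}=\sigma(y_j)$, and it fixes every $\Phi_i(f)$. Hence $\sigma Y_i\sim\Phi_i(X)$, and $\sigma Y_i=Y_i$ by Lemma 2.

The group $\Gamma_i$ permutes the orbits of $\mathrm{Gal}(\bar K/L)$ on $Y_i\times Y_i$. By (7), it preserves each of them. Suppose that $y,y'\in Y_i$ agree at the index $j$. Then $\sigma y$ and $\sigma y'$ agree at $\sigma j$. This pair is Galois conjugate over $L$ to $(y,y')$, so $y$ and $y'$ also agree at $\sigma j$. By transitivity, $y=y'$.

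Thus the projection of $Y_i$ to any one component is injective. For $i\le3$, the projection to the identity component is a set $Y\subset\bar K^m$ with $Y\sim X$. By Lemma 2, it is the same set for $i=1,2,3$.

*Step 2: the points are rational.* Let $y\in Y$ and $F'=F(y)$. Since $Y$ is Galois stable, $[F':F]\le D$. For $i\le3$, let $\tilde y\in Y_i$ be the unique point above $y$. By this uniqueness, $F(\tilde y)=F'$.

By Step 1, $\hat\Gamma_i$ preserves the Galois orbit of $\tilde y$. So the stabilizer of $\tilde y$ in $\hat\Gamma_i$ maps onto $\Gamma_i$, with kernel $\mathrm{Gal}(\bar K/F')$. This stabilizer permutes the components of $\tilde y$, and therefore preserves $F'$. We obtain an action of $\Gamma_i$ on $F'$ that extends its action on $F$ and satisfies $\tilde y_\sigma=\sigma y$.

Theorem 2 supplies the other hypotheses of Lemma 5. Hence $y\in F^m$, and $Y_i=\Phi_i(Y)$ for $i\le3$, where the maps (12) are now defined on all of $F^m$.

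*Step 3: the fourth chart.* Since $T_H$ is a multiple of a field embedding and monomials are homogeneous, $Y\sim X$ implies $T_H(Y)\sim T_H(X)$. By Step 1 and Lemma 2, the projection of $Y_4$ to the component $H$ is $T_H(Y)$.

In particular, all points of $Y_4$ are defined over $F^\sharp$. The group $\Gamma_4$ permutes them, and fixes each by (7). If one component of such a point is $T_Hy$, then its component at $\sigma H$ is $T_{\sigma H}y$. Hence $Y_4=\Phi_4(Y)$.

*Step 4: the points lie in $W$.* Each equation in (8)–(10) states that a linear form vanishes at one of $\Phi_1(f)$, $\Phi_2(f)$, $\Phi_4(f)$. These equations hold on $X$, so by Lemma 2 they hold on $Y$. By Theorem 2, the finite poles of $Y$ lie in a set of degree at most $\omega N<N/64$. Theorem 4 gives $Y\subset W$.

Now $\Phi_i(X\triangle Y)\sim\emptyset$ for every $i$. Evaluating at the active places and applying Lemma 1, we find $X\triangle Y\in\mathcal C$. Therefore

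$$\mathrm{dist}(X,\mathcal C)\le|Y|\le4d\min_i\delta_i\le4d\,\mathrm{Rej}(X).$$

This proves (2). The other claims were proved in Section IV. ∎

The result also has a bipolar form. List the words of $\mathcal C^\perp$ as the rows of a matrix and replace each entry $x$ by $(-1)^x$. The matrix has $n$ columns and at most $n^{c_d}$ rows, and any $d-1$ entries of a random row are independent uniform signs.

Consider the Cayley graph on $\mathcal C^\perp$ generated by the checks, weighted as in the tester. The entrywise product of the columns in $X$ is an eigenvector with eigenvalue $\lambda_X=1-2\,\mathrm{Rej}(X)$, so

$$1-\frac{4\,\mathrm{dist}(X,\mathcal C)}d\ \le\ \lambda_X\ \le\ 1-\min\Big\{\frac{\mathrm{dist}(X,\mathcal C)}{2d},\frac{\epsilon_0}8\Big\}.$$

Every eigenvalue close to $1$ thus comes from a product of a few columns. This is a derandomized $n$-dimensional hypercube in the sense of [5], [6], with polynomially many vertices.

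## VI. CONCLUSION

At any fixed distance, local testability with the optimal order of queries and soundness is compatible with redundancy $\mathcal O(\log n)$. The codes keep the minimum distance of Reed-Muller codes while using only a small family of their checks.

The constant $c_d$ is very large, and it remains open whether it can approach the BCH value of about $d/2$. As for Reed-Muller codes, the soundness bound is capped at an absolute constant. Our codes are invariant under the translations of $W$, but we do not obtain the full affine invariance that some applications in [5] use.

## APPENDIX A

Here we construct the fields and prove parts 1)–3) of Theorem 3. Let $t\in A$ act on $\bar K$ through the additive polynomial

$$\psi(x)=x+gx^u+x^q.$$

This is a Drinfeld module of rank $r$ [21]. If $a\in A$ and $a(1)=1$, then $a$ acts through a monic additive polynomial $\psi_a$ over $\mathbb F_2[g]$, of degree $q^{\deg a}$ and with linear coefficient $1$. Its roots form a free $A/a$-module $\Lambda_a$ of rank $r$. The nonzero roots are integral and have product $1$, so they are units at all finite places.

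*Valuations.* Fix an infinite valuation $v$ of $\bar K$, and put $\beta=1/(u-1)$. Comparing the three terms of $\psi$ gives

$$v(\psi(x))=\begin{cases}uv(x)-1,&-1/u<v(x)<\beta,\\qv(x),&v(x)<-1/u.\end{cases}\tag{13}$$

As $\Lambda_a$ is finite and stable under $\psi$, its elements have valuation at least $-1/u$.

If $v(c)=\beta$, then $c^{-1}\psi(cx)$ has $v$-integral coefficients and reduces to $x+c'x^u$ with $c'\ne0$. Hence $c^{-1}\psi_a(cx)$ reduces to a separable polynomial of degree $u^{\deg a}$. It follows that the submodule

$$\Lambda_a^+=\{x\in\Lambda_a:v(x)\ge\beta\}$$

has $u^{\deg a}$ elements, and that its nonzero elements have valuation exactly $\beta$. The same count for the divisors of $a$ shows that $\Lambda_a^+$ is free of rank $r-1$. Since $A/a$ is self-injective, $\Lambda_a^+$ is the kernel of a surjective linear form $\lambda_v:\Lambda_a\to A/a$.

By (13), iterating $\psi$ takes any element of $\Lambda_a\setminus\Lambda_a^+$ to one of valuation $-1/u$. The valuation of such an element is therefore one of the numbers

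$$\beta_1=-1/u,\qquad\beta_{j+1}=(1+\beta_j)/u,$$

and $\beta_j$ has denominator exactly $u^j$.

If $x,x'\in\Lambda_a$ both have valuation $\beta_j$, then $v(x+x')>\beta_j$. For $j=1$, the two dominant terms of $\psi(x)$ must cancel, so $v(x^u+g)>-1$. The same holds for $x'$, and we add the two. For $j>1$, apply $\psi^{j-1}$ to reduce to $j=1$.

Since $[\Lambda_a:\Lambda_a^+]=2^{\deg a}$, exactly $\deg a$ different values $\beta_j$ occur. Thus $u^{\deg a}$ divides the ramification index of $K(\Lambda_a)/K$ at infinity.

*The Galois group.* Let $G$ be the subgroup of $\mathrm{Gal}(K(\Lambda_a)/K)$ that fixes the constants. The Weil pairing [20], [21] identifies the Galois module $\bigwedge^r\Lambda_a$ with the $a$-torsion of the rank one module in which $t$ acts by $x+x^2$. That torsion is algebraic over $\mathbb F_2$, so $G\subset SL_r(A/a)$.

An element $\sigma$ of the wild inertia group at $v$ lies in $G$ and satisfies $v(\sigma x-x)>v(x)$ for $x\ne0$. It therefore fixes $\Lambda_a^+$ pointwise. Having determinant one, it is of the form

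$$x\mapsto x+\lambda_v(x)y,\qquad y\in\Lambda_a^+.\tag{14}$$

There are $u^{\deg a}$ such maps, and the wild inertia group has at least this order. So all of them belong to $G$.

As $v$ varies, the forms $\lambda_v$ generate the dual of $\Lambda_a$. Otherwise they would have a common zero $x\ne0$, which would be a function with zeros and no poles. Over each local factor of $A/a$, some $r$ of the forms are therefore a basis. Taking $y$ in (14) to be supported in that factor gives all its elementary matrices. Hence $G=SL_r(A/a)$.

*Proof of 1).* At a finite place, reduction is injective on $\Lambda_a$, so the place is unramified. Modulo a place above $g=0$ we have $x^q\equiv x+\psi(x)$. The Frobenius element of every such place is thus the scalar $\sigma_0=1+t$. Since $g=0$ is rational, $\sigma_0$ and $G$ generate the Galois group.

For $a=t^s$ or $a=t^s\mathfrak p$, the order of $\sigma_0$ divides a power of two times $b-1$, so it is prime to $r$. Hence $\langle\sigma_0\rangle\cap G=1$, and the Galois group is $G\times\langle\sigma_0\rangle$. Let $F$ and $F^\sharp$ be the fixed fields of $\sigma_0$ in these two cases. They have the stated Galois groups, and $g=0$ splits completely in them. The inertia groups lie in $G$, so the ramification index at infinity is unchanged.

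*Proof of 2).* Put $K_s=K(\Lambda_{t^s})$. The group $G_s=\mathrm{Gal}(K_s/K_1)$ is a $2$-group containing $\sigma_0$. Fix an $\mathbb F_2$-basis $z_1,\dots,z_r$ of $\Lambda_t$, and consider all tuples $(x_1,\dots,x_r)$ with $\psi^{s-1}(x_j)=z_j$. Each is a basis of $\Lambda_{t^s}$, so $G_s$ acts freely on them.

The reciprocals of the roots of $\psi^{s-1}(x)-z_j$ have sum $1/z_j$. Summing over all the tuples, we get

$$\sum\frac1{x_1\cdots x_r}=\frac1{z_1\cdots z_r}\ne0.$$

So for some tuple, $\theta=1/(x_1\cdots x_r)$ has nonzero trace to $K_1$. By the valuation bounds, $\theta\in\mathcal L_{K_s}(\gamma)$.

In characteristic two, a $2$-group has a nonzero fixed vector in every nonzero representation. Every nonzero left ideal of $K_1[G_s]$ therefore contains $\sum_{\sigma\in G_s}\sigma$. It follows that the annihilator of $\theta$ is zero, and that its conjugates form a basis of $K_s/K_1$. Their sums over the cosets of $\langle\sigma_0\rangle$ are $N/|SL_r(\mathbb F_2)|\ge2^{-r^2}N$ independent elements of $\mathcal L_F(\gamma)$.

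The monomials in $z_1,\dots,z_r$ with exponents less than $q$ span $K_1$ over $K$ and lie in $\mathcal L_{K_1}(2r)$. Multiplying them by the conjugates of $\theta$ and taking traces to $F$ shows that $\mathcal L_F(2r+1)$ spans $F$.

*Proof of 3).* Let $\zeta$ be primitive in $\mathbb F_q$. As $\gcd(u-1,q-1)=1$, we can write $\zeta=\alpha^{1-u}$ with $\alpha\in\mathbb F_q$. The substitution $g\mapsto\zeta g$ turns $\psi(x)$ into $\alpha\psi(x/\alpha)$, so it extends to an automorphism of $K_s$. This automorphism preserves $F$, which is the largest subextension in which $g=0$ splits completely.

Raise its restriction to $F$ to a power prime to $q-1$, chosen so that the order of the result $\tau$ has only prime factors dividing $q-1$. Then $\tau$ still multiplies $g$ by a primitive element. Also $\tau^{q-1}\in\Gamma$ has odd order, which must divide $|SL_r(\mathbb F_2)|$. We take $\Gamma_3=\langle\tau\rangle$. ∎

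## APPENDIX B

Here we prove parts 4) and 5) of Theorem 3. For an $A/\mathfrak p$-hyperplane $H\subset\Lambda_{\mathfrak p}$ put

$$m_H(x)=\prod_{h\in H}(x+h),\qquad j_H=\prod_{0\ne h\in H}h.$$

The additive polynomial $m_H\circ\psi$ vanishes on $H$. Hence $m_H\circ\psi=\psi'\circ m_H$ for a monic additive polynomial $\psi'$ of degree $q$. Adding $m_H$ to both sides and comparing the lowest terms gives

$$\psi'(x)=x+g_Hx^u+x^q,\qquad g_H=g\,j_H^{1-u}.$$

Both $j_H$ and $g_H$ are integral. They are fixed by $\sigma_0$, so they belong to $F^\sharp$.

Let $v$ be an infinite valuation of $\bar K$, and put $\rho_H=-v(g_H)$. Since $|H|=B$,

$$\rho_H=1+\frac{v(j_H)}\beta=B-\sum_{0\ne h\in H}\Big(1-\frac{v(h)}\beta\Big).\tag{15}$$

For $H(v):=\Lambda_{\mathfrak p}^+$ this equals $B$. The summand is constant on each nonzero coset of $\Lambda_{\mathfrak p}^+$, and its sum over all nonzero $h\in\Lambda_{\mathfrak p}$ is $b^r-1$. Any other hyperplane contains a fraction $1/b$ of each coset. For it, $\rho_H=B-(b^r-1)/b=1/b$. In particular, $g_H$ is never constant, and $H(v)$ depends only on the restriction of $v$ to $F^\sharp$.

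Fix a hyperplane $H_0$, and extend $g\mapsto g_{H_0}$ to an embedding $\iota$ of $K_s$ over $\mathbb F_q$. The $t^s$-torsion of $\psi'$ is $m_{H_0}(\Lambda_{t^s})$. So there is an $\eta\in GL_r(A/t^s)$ with

$$\iota(x)=m_{H_0}(\eta x),\qquad x\in\Lambda_{t^s}.\tag{16}$$

This shows that $\iota$ commutes with $\sigma_0$, and hence $\iota(F)\subset F^\sharp$. It also shows that the stabilizer of $H_0$ in $\Gamma_4$ fixes the image of $\iota$.

We may therefore define $\iota_{\sigma H_0}=\sigma\iota$ for $\sigma\in\Gamma_4$, and put $T_H=j_H^r\,\iota_H$. Then $\sigma T_H=T_{\sigma H}$. As $j_H$ and $\iota_H(g)=g_H$ are integral, $T_H$ preserves integrality. This proves 4).

The valuation $v_H=(v\circ\iota_H)/\rho_H$ is a normalized infinite place of $F$. By (15), $v(j_H^r)=\gamma(\rho_H-1)$, which gives (6).

Finally, choose $v$ with $H(v)=H_0$, and replace it by $v\circ\sigma$. Here $\sigma$ is uniform in $SL_r(A/t^s)$ and acts trivially on $\Lambda_{\mathfrak p}$, so the distinguished hyperplane remains $H_0$. By (16), $\sigma\iota=\iota\circ(\eta^{-1}\sigma\eta)$. Both $\sigma$ and $\eta^{-1}\sigma\eta$ are uniform in $\Gamma$, which is transitive on the infinite places of $F$. Hence both places in 5) are uniform. ∎

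## REFERENCES

[1] A. Amini and F. Marvasti, "Deterministic construction of binary, bipolar and ternary compressed sensing matrices," *IEEE Trans. Inf. Theory*, vol. 57, 2011.

[2] F. J. MacWilliams and N. J. A. Sloane, *The Theory of Error-Correcting Codes*. North-Holland, 1977.

[3] N. Alon, T. Kaufman, M. Krivelevich, S. Litsyn, and D. Ron, "Testing Reed-Muller codes," *IEEE Trans. Inf. Theory*, vol. 51, 2005.

[4] A. Bhattacharyya, S. Kopparty, G. Schoenebeck, M. Sudan, and D. Zuckerman, "Optimal testing of Reed-Muller codes," in *Proc. FOCS*, 2010; arXiv:0910.0641.

[5] B. Barak, P. Gopalan, J. Håstad, R. Meka, P. Raghavendra, and D. Steurer, "Making the long code shorter," in *Proc. FOCS*, 2012; arXiv:1111.0405.

[6] P. Gopalan, S. Vadhan, and Y. Zhou, "Locally testable codes and Cayley graphs," in *Proc. ITCS*, 2014; arXiv:1308.5158.

[7] D. Kane and R. Meka, "A PRG for Lipschitz functions of polynomials with applications to sparsest cut," in *Proc. STOC*, 2013.

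[8] I. Dinur, S. Evra, R. Livne, A. Lubotzky, and S. Mozes, "Locally testable codes with constant rate, distance, and locality," in *Proc. STOC*, 2022.

[9] P. Panteleev and G. Kalachev, "Asymptotically good quantum and locally testable classical LDPC codes," in *Proc. STOC*, 2022.

[10] H. Randriambololona, "Asymptotically good binary linear codes with asymptotically good self-intersection spans," *IEEE Trans. Inf. Theory*, vol. 59, 2013.

[11] A. Bassa, P. Beelen, A. Garcia, and H. Stichtenoth, "Towers of function fields over non-prime finite fields," *Moscow Math. J.*, vol. 15, 2015.

[12] R. Pink, "Compactification of Drinfeld modular varieties and Drinfeld modular forms of arbitrary rank," *Manuscripta Math.*, vol. 140, 2013.

[13] M. Sipser and D. Spielman, "Expander codes," *IEEE Trans. Inf. Theory*, vol. 42, 1996.

[14] Y. Dikstein, I. Dinur, and A. Lubotzky, "Low acceptance agreement tests via bounded-degree symplectic HDXs," in *Proc. FOCS*, 2024.

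[15] M. Bafna, N. Lifshitz, and D. Minzer, "Constant degree direct product testers with small soundness," in *Proc. FOCS*, 2024.

[16] B. Bekka, P. de la Harpe, and A. Valette, *Kazhdan's Property (T)*. Cambridge Univ. Press, 2008, Ch. 1.

[17] J. Milnor, *Introduction to Algebraic K-Theory*. Princeton Univ. Press, 1971.

[18] R. K. Dennis and M. R. Stein, "$K_2$ of discrete valuation rings," *Adv. Math.*, vol. 18, 1975.

[19] R. K. Dennis and M. R. Stein, "Injective stability for $K_2$ of local rings," *Bull. Amer. Math. Soc.*, vol. 80, 1974.

[20] G.-J. van der Heiden, "Weil pairing for Drinfeld modules," *Monatsh. Math.*, vol. 143, 2004.

[21] M. Papikian, *Drinfeld Modules*. Springer, 2023, Ch. 3.
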